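\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\T{\mathbf T}\def\Z{\mathbf Z}\def\R{\mathbf R}\def\C{\mathbf C}
\let\al=\alpha \let\ga=\gamma \let\ka=\kappa \let\la=\lambda \let\ep=\epsilon
\let\na=\nabla \let\pa=\partial
\def\Q{\mathbb Q}\def\cG{\mathcal G}\def\cL{\mathcal L}\def\cB{\mathcal B}
\def\cA{\mathcal A}\def\cN{\mathcal N}\def\cF{\mathcal F}\def\cP{\mathcal P}
\def\sC{\mathsf C}\def\sg{\mathsf g}\def\sM{\mathsf M}\def\cc{\mathsf c}
\def\be{\mathbf e}\def\bw{\mathbf w}\def\bz{\mathbf z}\def\fm{\mathfrak m}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

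\title[Anomalous dissipation of Alfv\'en waves]
{Anomalous dissipation of Alfv\'en waves with unequal viscosity and resistivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the unforced incompressible MHD equations on the three-dimensional torus near a homogeneous magnetic field. For every magnetic Prandtl number other than one and every $N$, we construct a single Alfv\'en wave, arbitrarily small in $C^N$, which turns a fixed amount of energy into heat by time $C\log(1/\mu)$ along a sequence of resistivities $\mu\to0$. The heat is released at a rate independent of $\mu$, and the logarithmic waiting time is optimal. When viscosity and resistivity are equal, every Alfv\'en wave needs a time of order $1/\mu$.
\end{abstract}

\maketitle

\section{Introduction}

We study the incompressible magneto-hydrodynamics (MHD) equations without external force on $\T^3$, $\T=\R/2\pi\Z$:
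\begin{equation}\label{MHD}
\left\{\begin{array}{l}
\pa_tv-\nu\Delta v+v\cdot\na v+\na p=b\cdot\na b,\\
\pa_tb-\mu\Delta b+v\cdot\na b=b\cdot\na v,\\
\dv v=\dv b=0.
\end{array}\right.
\end{equation}
Here $\nu>0$ is the viscosity, $\mu>0$ is the resistivity, and $P=\nu/\mu$ is the magnetic Prandtl number. The energy converted into heat up to time $t$ is
\[
\mathcal D(t)=\int_0^t\big(\nu\|\na v\|_{L^2}^2+\mu\|\na b\|_{L^2}^2\big)dt'.
\]
See \cite{ST} for the basic theory of \eqref{MHD}.

Small \emph{localized} perturbations of a homogeneous field $B_0$ are well understood. Bardos, Sulem and Sulem \cite{BSS} proved their global stability in the ideal case. Cai--Lei \cite{CL} and He--Xu--Yu \cite{HXY} treated $\nu=\mu$, and Wei--Zhang \cite{WZ} treated $|\nu-\mu|\ll\nu+\mu$, all with a smallness condition independent of the dissipation. For general $\nu,\mu$, with a threshold depending on them, see \cite{JRZ}. The solutions in \cite{CL,HXY,WZ} stay uniformly Lipschitz and dissipate on the diffusive time scale $1/\mu$.

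The physical question behind these works, recalled in \cite{WZ}, points the other way. The solar corona is heated although $\nu$ and $\mu$ are tiny, so one asks whether small, large-scale waves can dissipate at a rate independent of $\mu$. Califano and Chiuderi \cite{CC} gave numerical evidence for this. The classical mechanism of phase mixing \cite{HP} needs a time $\mu^{-1/3}$. Rigorous examples of non-vanishing dissipation in the interior of a fluid rely on a rough prescribed velocity \cite{DEIJ} or on a force depending on the viscosity \cite{BD,Chk}. The unforced construction of \cite{JY} uses data depending on the viscosity, and its lower bound still tends to zero. Weak solutions of ideal MHD that lose energy are constructed in \cite{GS}, but not as limits of \eqref{MHD}.

After a scaling we may take $B_0=\frac12e_1$. In a frame moving with velocity $-B_0$, we use the Els\"asser variables
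\[
Z=v+b+B_0,\qquad W=v-b+B_0 .
\]
With $\mu_1=\frac{\nu+\mu}2$ and $\mu_2=\frac{\nu-\mu}2$, the system becomes
\begin{equation}\label{Els}
\left\{\begin{array}{l}
\pa_tW+Z\cdot\na W+\na p=\mu_1\Delta W+\mu_2\Delta Z,\\
\pa_tZ+W\cdot\na Z+\na p=\mu_1\Delta Z+\mu_2\Delta W,\\
\dv W=\dv Z=0.
\end{array}\right.
\end{equation}
A \emph{pure Alfv\'en wave} is a state $v=z$, $b=B_0+z$, that is, $W=0$ and $Z=e_1+2z$. It is a steady solution of \eqref{Els} in the ideal case \cite{Cha}. If $\nu=\mu$, it stays pure and solves the heat equation (compare \cite{Bog}).

Our purpose is to show that the terms with $\mu_2$, which are a perturbation in \cite{WZ}, produce resistivity-independent heating once the wave is periodic. For every $P\ne1$ and every $N$, we find one pure Alfv\'en wave, arbitrarily small in $C^N$ and independent of $\nu,\mu$, such that
\[
\mathcal D(T_j)\ge c>0,\qquad T_j\le C\log(1/\mu),
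\]
along a sequence $\mu=\mu^{(j)}\to0$, $\nu=P\mu$. The logarithm cannot be improved, and no such wave exists for $P=1$. The precise statement is Theorem \ref{thm:main}. We know of no earlier example of this kind with a fixed classical datum and no force.

The mechanism is as follows. Let $Z$ be horizontal, and perturb $(W,Z)$ by $(w,y)\cos\la x_3$ with $w,y$ horizontal and $\la\sim\mu^{-1/2}$. To leading order the pressure disappears:
\begin{equation}\label{layer0}
\pa_tw+Z\cdot\na w=-\la^2(\mu_1w+\mu_2y),\qquad
\pa_ty+w\cdot\na Z=-\la^2(\mu_1y+\mu_2w).
\end{equation}
The strain of the wave turns $w$ into $y$. Unequal diffusion turns $y$ back into $w$, and this loop can grow at a rate independent of $\mu$. Double-diffusive instabilities of this type are known at the linear level for rotating flows with an azimuthal field, from short-wave analysis \cite{KSF,Kir} and from numerics \cite{RSSM}. We need such an instability for arbitrarily small waves, and we must follow it to an amplitude independent of $\mu$. The proof has four ingredients.
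\begin{itemize}
\item An explicit small wave for which \eqref{layer0} is unstable for both signs of $\nu-\mu$, with nearly the same growth rate on all field lines.
\item Perturbations which keep the wave pure and keep the period of its field lines. The ideal flow leaves them at rest. Hence infinitely many of them, one for each value of $\mu$, fit into one datum.
\item Coordinates which follow the layers. The layers have thickness $\mu^{1/2}$ and are displaced by much more than that. In the new coordinates the nonlinearity loses only one derivative along the layers.
\item A time-dependent weight which absorbs this loss and separates the growing frequencies from the low ones.
\end{itemize}
The general scheme for passing from linear to nonlinear instability goes back to \cite{GuS,Gre}, and we use a shrinking radius of analyticity as in \cite{Che}.

The result has clear limits. It holds along a sequence of resistivities, the datum is specially prepared and has finite regularity, and the dissipated fraction of the energy is small. Analyticity along the layers is used to exclude secondary shear instabilities. What happens for generic waves remains open.

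\section{The weighted Wiener spaces and moving coordinates}

\subsection{Weighted Wiener spaces}

Fix $0<6\eta<\ga_*$, $0<\rho<\frac14$, $r>0$, $K\ge1$ and $\delta_*>0$ with $K\delta_*\le\min(5\eta\rho,\frac12)$. Let $\la$ be an integer, large in terms of all these numbers, and $\ep=1/\la$. Set
\[
T=\frac1{5\eta}\log(\delta_*\la^{1/4}),\qquad \delta(t)=\ep^{1/4}e^{5\eta t},\qquad L(t)=(\ga_*-6\eta)(T-t).
\]
Thus $\delta(T)=\delta_*$. For $k=(k_h,k_3)\in\Z^3$ and $0\le t\le T$, let $|k_h|=|k_1|+|k_2|$, $d(k)=\operatorname{dist}(k_3,\la\Z)$, and
\begin{align*}
\phi(t,k)&=\Big(\rho-K\!\int_0^t\!\delta\Big)\min(|k_h|,\la^3)
+\min_{n\in\Z}\big\{(r-\ep^{1/4}t)|k_3-n\la|+L(t)1_{n\ne0}\big\},\\
\langle k\rangle&=1+|k_h|+\ep|k_3|,\qquad
\cG(t,k)=1+K\delta|k_h|+\ep^{1/4}d(k)+\ep^2|k|^2 .
\end{align*}
We identify symbols with Fourier multipliers. For $s=0,1,2,3$ define
\[
\|f\|_s=\sum_k\langle k\rangle^se^{\phi(t,k)}|\hat f(k)|,\qquad
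\|f\|_*=\sum_ke^{3\rho|k_h|+2r|k_3|}|\hat f(k)| .
\]
For fixed $\la$ the function $\phi\ge0$ is bounded. So $\|f\|_s$ is finite for every smooth $f$, and it dominates $\|f\|_{L^\infty}$.

Let $\Pi$ and $\Pi_0$ be the projections on $\{|k|\le\la/4\}$ and $\{|k_3|\le\la/2\}$, and let $\Q=\na\Delta^{-1}\dv$. A vector $f=(f^h,f^3)$ is horizontal if $f^3=0$.

\begin{lemma}\label{lem:W}
Let $\omega=K^{-1}+2\delta_*$. With $C$ depending only on $\rho$, and $C_r$ only on $\rho,r$:
\begin{enumerate}
\item $\|fg\|_s\le\|f\|_s\|g\|_s$ and $\|fg\|_s\le C(\|f\|_s\|g\|_0+\|f\|_0\|g\|_s)$.
\item $\cG\le1-\pa_t\phi+2\ep^2|k|^2$, $\ \delta\langle k\rangle\le\omega\cG$, and $1+|k_h|+d\le\ep^{-1/4}\cG$. If $|k_3|>\la/2$, then $\pa_t\phi\le-(\ga_*-6\eta)$.
\item $\|U\|_s\le C\|U\|_*$. For a packet $f=Ue^{\pm i\la X_3}$ we have
\[
\|f\|_s\le Ce^L\|U\|_*,\qquad \|(\na U,\na^2U)e^{\pm i\la X_3}\|_s+\la\|\Pi f\|_s\le C_re^L\|U\|_* .
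\]
If $U$ is horizontal, then also $\la\|\Q f\|_s\le C_re^L\|U\|_*$.
\item $\la\|(1-\Pi)f^3\|_s\le C(\|f\|_{s+1}+\|\dv f\|_s)$ for $s=0,1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\phi$ is subadditive in $k$. Part (2) follows by differentiating each branch of the minimum, using $K\delta|k_h|\le\ep^2|k|^2$ when $|k_h|>\la^3$. For (3), write $k=l\pm\la e_3$. Then $\phi(k)\le\rho|l_h|+r|l_3|+L$. Moreover $1\le2\ep|l_3|$ if $|k|\le\la/2$, and $1/|k|\le2\ep$ otherwise. On horizontal vectors the symbol of $\Q$ is bounded by $|k_h|/|k|$. For (4), note that $\la\le4(|k_h|+|k_3|)$ on the support of $1-\Pi$, and $|k_3\hat f^3|\le|k_h||\hat f|+|\widehat{\dv f}|$.
\end{proof}

Let $\Sigma_r=\{|\im X_1|,|\im X_2|\le4\rho,\ |\im X_3|\le2r\}$. If $f$ is holomorphic near $\Sigma_r$, a shift of contours and the Cauchy--Schwarz inequality give
\begin{equation}\label{hol}
\|f\|_*\le C\sup_{X\in\Sigma_r}\big(\|f(X+\cdot)\|_{L^2(\T^3)}+\|\pa_3f(X+\cdot)\|_{L^2(\T^3)}\big),
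\end{equation}
with $C$ independent of $r$.

\subsection{Moving coordinates}

Let $\Theta:\T^3\to\T^2$ be $C^1$ close to $X\mapsto X_h$, and assume that $F=D_h\Theta$ has determinant one. Put
\[
\Psi_0=(\Theta,X_3),\qquad Z^0=\pa_1\Psi_0,\qquad Z_\Theta=Z^0\circ\Psi_0^{-1}.
\]
The field $Z_\Theta$ is horizontal and divergence free, with mean $e_1$. All its field lines close after time $2\pi$. Define
\[
\sC_0=(D\Psi_0)^{-1},\qquad \be=\sC_0e_3,\qquad Aw=(\sC_0w\cdot\na)Z^0 .
\]
Then $(\sC_0w)^3=w^3$ and $\dv\be=0$. The range of $A$ is horizontal, and its horizontal block is $A_h=(\pa_1F)F^{-1}$. Differentiating $D\Psi_0\,\be=e_3$ gives
\begin{equation}\label{Ae3}
\sC_0^{-1}\pa_1\be=-Ae_3 .
\end{equation}

Given a scalar function $H(t,X)$ with $\na H$ small, let $x=\Psi(t,X)=\Psi_0(X)+He_3$. Its Jacobian $J$ and the matrix $\sC=J(D\Psi)^{-1}$ are affine in $\na H$:
\begin{equation}\label{cof}
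J=1+\be\cdot\na H,\qquad \sC w=J\sC_0w-(\sC_0w\cdot\na H)\be .
\end{equation}
In particular $\sC e_3=\be$ and $\sC Z^0=Je_1-\be\,\pa_1H$. With $\sg=J^{-1}\sC\sC^T$,
\[
\na_x=J^{-1}\sC^T\na,\qquad \dv_xw=J^{-1}\dv(\sC w),\qquad \Delta_x=J^{-1}\dv(\sg\na\,\cdot).
\]
We write $\sg_0,\Delta_0$ when $H=0$. Note that $\sg_0^{33}=1$. Let $\Q_H$ be the projection $\na_x\Delta_x^{-1}\dv_x$, written in the variable $X$.

\begin{lemma}\label{lem:Q}
If $\|D\Psi-I\|_1$ is small enough, then
\[
\Q_H=J^{-1}\sC^T\big(1+\Q(\sg-I)\big)^{-1}\Q\,\sC .
\]
This operator is bounded for $\|\cdot\|_1$, and it is a Lipschitz function of $D\Psi$ in that norm.
\end{lemma}

\begin{proof}
The equation $\dv(\sg\na\pi)=\dv(\sC f)$ reads $(1+\Q(\sg-I))\na\pi=\Q\,\sC f$. Solve it by a Neumann series, using Lemma \ref{lem:W}(1).
\end{proof}

\section{Instability of the layer equations}

\subsection{Main result}

Let $P\ne1$ and $\ka_0=\frac{P-1}{P+1}$, so that $0<|\ka_0|<1$. For $\al,m>0$ set
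\[
m_1=\al^2m,\qquad m_2=\ka_0m_1,\qquad \sM(w,y)=(m_1w+m_2y,\ m_1y+m_2w).
\]
Along one field line, \eqref{layer0} is generated by
\[
\cL_{a,n}(w,y)=(-\pa_1w,\,-aw)-n^2\sM(w,y)\quad\text{on }L^2(\T;\C^2\times\C^2).
\]
Here $a=a(X_1)$ is a continuous $2\times2$ matrix function, and $n\ge1$ labels the vertical harmonic.

Let $\Theta_0$ be the time-$\al$ flow on $\T^2$ of $\na^\perp\chi_0=(-\pa_2\chi_0,\pa_1\chi_0)$, where
\[
\chi_0=\cos3X_1+\cos(3X_1+X_2)+\beta\cos(4X_1+X_2)+\beta\sin(4X_1+2X_2).
\]
Write $F_0=D\Theta_0$ and $a_0=(\pa_1F_0)F_0^{-1}$. We regard $X_2$ as a parameter.

\begin{proposition}\label{prop:layer}
Let $0<\vartheta<\frac16$. There exist $\beta,m,g_*>0$ such that, for all small $\al>0$, the following hold with $\ga_*=\al^2g_*$ and $\eta=\vartheta\ga_*$.
\begin{enumerate}
\item $\|e^{t\cL_{a_0,n}}\|\le Ce^{(\ga_*+\eta/2)t}$, uniformly in $n\ge1$ and $X_2$.
\item On a neighbourhood $\mathcal U\subset C(\T;\C^{2\times2})$ of the set of all translates of the functions $a_0(\cdot,X_2)$, there are holomorphic maps $\ga(a)$ and $\cP(a)$ with
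\[
|\ga(a)-\ga_*|\le\eta/2,\qquad \big\|e^{t(\cL_{a,1}-\ga(a))}-\cP(a)\big\|\le Ce^{-\ga_*t/4}.
\]
The number $\ga(a)$ is invariant under translations of $a$, and real for real $a$.
\item The $w$-component of $\pa_2[\ga(a_0)]\,\cP(a_0)(0,F_0e_1\cos3X_1)$ is not identically zero on $\T^2$.
\end{enumerate}
\end{proposition}

\subsection{The Floquet exponents}

We have $\cF:=\log F_0=\al\mathsf E+O(\al^2)$ with $\mathsf E=D\na^\perp\chi_0$. For $|\ka|\le1$,
\[
\ka a_0-\pa_1(e^{\ka\cF})e^{-\ka\cF}
=\ka\int_0^1\big(e^{\theta\operatorname{ad}\cF}-e^{\ka\theta\operatorname{ad}\cF}\big)\pa_1\cF\,d\theta .
\]
Hence the substitution $w=e^{\ka\cF}\tilde w$ turns $\pa_1-\ka a_0$ into $\pa_1-\ka\al^2B$, where $B$ is holomorphic in $\ka$ and
\[
B=\tfrac{1-\ka}2[\mathsf E,\pa_1\mathsf E]+O(\al).
\]
Let $\mathsf N(X_2)$ be the mean of $\frac12[\mathsf E,\pa_1\mathsf E]$ in $X_1$. By Lemma \ref{lem:N}, its eigenvalues are $\pm\cc$, with
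\[
\cc^2=(27/2)^2\sin^2X_2+(32\beta^2)^2\cos^2X_2 .
\]
The monodromy matrix of $\pa_1\tilde w=\ka\al^2B\tilde w$ is $I+2\pi\ka\al^2\big((1-\ka)\mathsf N+O(\al)\big)$. For $|\ka|\le|\ka_0|$ its eigenvalues are therefore $e^{2\pi\Lambda_\pm}$, with
\begin{equation}\label{Floq}
\Lambda_\pm(\ka)=\pm\al^2\ka\big((1-\ka)\cc+O(\al)\big),
\end{equation}
and the error is holomorphic in $\ka$.

\subsection{Proof of Proposition \ref{prop:layer}}

Define
\[
g(m,\cc)=\tfrac12\Big(\sqrt{\ka_0^2m^2+4|\ka_0|m\cc}-\ka_0m\Big)-m .
\]
It is strictly increasing in $\cc$, positive for small $m$, and negative for large $m$. Choose $m$ to maximize $g(\cdot,27/2)$, and let $g_*$ be the maximum. Choose $32\beta^2<27/2$ so close to $27/2$ that $g(m,\cc)\ge(1-\vartheta/8)g_*$ for all $X_2$.

\smallskip\noindent{\bf Step 1.} The spectrum in $\re\ga\ge0$.

Put $\zeta=\ga+n^2m_1$, $\ka=n^2m_2/\zeta$ and $\Lambda=\zeta(1-\ka^2)$. Then $|\ka|\le|\ka_0|$. Eliminating $y$, the equation $(\ga-\cL_{a_0,n})(w,y)=(f_1,f_2)$ becomes
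\begin{equation}\label{res}
(\pa_1+\Lambda-\ka a_0)w=f_1-\ka f_2,\qquad \zeta y=f_2-(a_0+n^2m_2)w .
\end{equation}
Here $\re\Lambda=(1-|\ka|^2)\re\zeta\ge(1-\ka_0^2)n^2m_1$. Since $\ka\to0$ as $|\ga|\to\infty$, the resolvent is bounded for large $|\ga|$.

By \eqref{res}, $\ga$ is in the resolvent set unless $\Lambda\in\Lambda_\pm(\ka)+i\Z$. In that case real parts give $|\ka|\ge cn^2$. So $n$ is bounded and $|\zeta|\le C\al^2$, uniformly in $\al$. It follows that $\Lambda=\Lambda_\pm(\ka)$. By \eqref{Floq}, $\hat\zeta=\zeta/\al^2$ satisfies
\[
\hat\zeta^2+\ka_0n^2m\,\hat\zeta=\pm\ka_0n^2m\,\cc+O(\al),\qquad \re\hat\zeta\ge n^2m .
\]
For $\al=0$, one of the four roots is $n^2m+g(n^2m,\cc)$, and it is simple. The other three have real part at most $|\ka_0|n^2m$.

Thus, for small $\al$, every spectral point with $\re\ga\ge0$ satisfies $\re\ga\le\ga_*+\eta/4$. For $n=1$, the implicit function theorem gives exactly one such point. It is real and equals
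\begin{equation}\label{gam}
\ga(a_0)=\al^2\big(g(m,\cc(X_2))+O(\al)\big).
\end{equation}
The determinant of the periodic problem \eqref{res} has a simple zero there. So the resolvent has a simple pole, whose residue $\cP(a_0)$ has rank one.

\smallskip\noindent{\bf Step 2.} Semigroup bounds.

We use the Gearhart--Pr\"uss theorem \cite[Theorem V.1.11]{EN}: a strongly continuous semigroup on a Hilbert space is exponentially stable if the resolvent of its generator exists and is bounded in the right half-plane. Applied to a shift of $\cL_{a_0,n}$, it gives the bound in (1) for each $n$ and $X_2$, with room in the exponent. Applied to $\cL_{a_0,1}$ on the kernel of $\cP(a_0)$, it shows that the semigroup is bounded there.

By the Dyson series, $e^{\cL_{a,n}}$ depends holomorphically on $a$ in operator norm. Upper semicontinuity of the spectrum and compactness in $X_2$ now give (2), and uniformity in (1) for bounded $n$. When $n^2(m_1-|m_2|)\ge\|a_0\|_{L^\infty}$, the semigroup is a contraction.

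\smallskip\noindent{\bf Step 3.} Non-vanishing.

By \eqref{gam}, the real-analytic function $X_2\mapsto\ga(a_0)$ is not constant. So it suffices to show that the $w$-component of $\cP(a_0)(0,F_0e_1\cos3X_1)$ is nonzero for one value of $X_2$. By \eqref{res}, this means
\[
I:=\int_\T\ell\cdot e^{(1-\ka)\cF}e_1\cos3X_1\,dX_1\ne0,
\]
where $\ell$ is the periodic solution of $-\pa_1\ell+\Lambda\ell-\ka\al^2B^T\ell=0$ with $|\ell(0)|=1$.

We have $\ell=\ell(0)+O(\al^2)$. Since $\Lambda>0$, the vector $\ell(0)$ is $O(\al)$ close to a unit left eigenvector $\ell_0$ of $\mathsf N$ for the eigenvalue $(\operatorname{sgn}\ka_0)\cc$. Take $X_2=(\operatorname{sgn}\ka_0)\pi/2$. By Lemma \ref{lem:N}, $e_2$ is a right eigenvector for the same eigenvalue, so $\ell_0\cdot e_2\ne0$. The same lemma gives
\[
I=-9\pi\al(1-\ka)\,\ell_0\cdot e_2+O(\al^2)\ne0 . \qed
\]

\section{Anomalous dissipation for the MHD equations}

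\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $N\ge3$ be an integer, $P>0$ and $\nu=P\mu$. Consider \eqref{MHD} with data $v=z$, $b=B_0+z$, where $z\in C^N(\T^3)$ is divergence free.
\begin{enumerate}
\item Let $P\ne1$ and $\varepsilon_0>0$. There exist $z$ with $\|z\|_{C^N}\le\varepsilon_0$, constants $c,C,\tau>0$, and sequences $\mu^{(j)}\to0$ and $\tau\le T_j\le C\log(1/\mu^{(j)})$ with the following property. For $\mu=\mu^{(j)}$, the solution is classical on $[0,T_j]$, and
\[
\nu\int_{T_j-\tau}^{T_j}\|\na v\|_{L^2}^2dt\ge c,\qquad
\mu\int_{T_j-\tau}^{T_j}\|\na b\|_{L^2}^2dt\ge c .
\]
\item If $P=1$, then for every $z$ the solution is global and $\mathcal D(t)\le2\mu t\|\na z\|_{L^2}^2$.
\item For every $P$ and $z$, there is $C$ independent of $\mu$ such that $\mathcal D(t)\le C\mu e^{Ct}$ as long as the solution is classical. Hence the logarithm in (1) is optimal.
\end{enumerate}
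\end{theorem}

\begin{remark}
By weak-strong uniqueness, (1) holds for every Leray--Hopf solution with this datum. The datum is horizontal and even in $x_3$. So (1) also holds in the slab $\T^2\times[0,\pi]$ with the Navier-slip boundary condition used in \cite{WZ}. In particular, the decay assumption on the data in \cite{WZ} cannot be replaced by smallness in any unweighted $C^N$ norm.
\end{remark}

We use two standard facts about \eqref{MHD} with fixed $\nu,\mu>0$. A classical solution continues as long as it stays bounded. If it exists on a compact time interval, so do the solutions with nearby data in $H^1$, and they depend continuously on the data.

\smallskip
Let $P\ne1$. Apply Proposition \ref{prop:layer} with $\vartheta=1/(50N)$. The remaining parameters are chosen in the order
\[
\al,\quad\rho,\quad\sigma,\quad K,\quad\delta_*,\quad\Theta,\quad r,\quad\la .
\]
From now on, $c$ and $C$ may depend on $\al,\rho$, but not on the later parameters. A constant $C_\Theta$ may depend on everything except $\la$ and $t$. Note that $C_\Theta\ep\le\delta(t)^2$ for large $\la$.

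Let $\mathcal C$ be the set of real maps $\Theta$ as in Section 2.2 which are even in $X_3$, holomorphic near $\Sigma_0$, and satisfy
\[
\|\Theta-\Theta_0\|_{C^4(\Sigma_0)}<\sigma .
\]
Given $\Theta\in\mathcal C$, we take $r$ so small that these conditions hold on $\Sigma_r$. For small $\al$, the map $\Theta_0$ is holomorphic and $O(\al)$ close to the identity on a strip of width $3$. By \eqref{hol}, all coefficients of Section 2.2 are then bounded by $C$ in $\|\cdot\|_*$, and differ from those of $\Theta_0$ by at most $C\sigma$. We take $\al$ and then $\sigma$ so small that $\|D\Psi_0-I\|_2$ is below a small constant depending only on $P$.

\begin{proposition}\label{prop:step}
There exist $c_0,\tau>0$ with the following property. For every $\Theta\in\mathcal C$ and all large $\la$, there is $\Theta^\la\in\mathcal C$ with $\|\Theta^\la-\Theta\|_{C^{N+1}(\Sigma_0)}\le C_\Theta\ep$, such that the solution of \eqref{Els} with $\mu_i=m_i\ep^2$ and data $(W,Z)=(0,Z_{\Theta^\la})$ is smooth on $[0,T]$, and
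\begin{equation}\label{gain}
\|W(T)\|_{L^2}^2-\|W(T-\tau)\|_{L^2}^2>c_0 .
\end{equation}
\end{proposition}

The constants $c_0,\tau$ do not depend on $\Theta$. This is what allows us to iterate. The next four subsections prove the proposition.

\subsection{The initial data and the growing packet}

For small $\rho,\sigma$, the functions $A_h(X+\cdot\,e_1)$, $X\in\Sigma_r$, lie in $\mathcal U$, at a fixed distance from its boundary. So $\ga=\ga(A_h)$ is a holomorphic function of $(X_2,X_3)$ near $\Sigma_r$. Define
\[
\chi=\frac{\delta_*}{3T}e^{-\ga T}\sin3X_1 .
\]
Let $\Phi(\cdot,X_3)$ be the time-one flow of $\cos(\la X_3)\na^\perp\chi$, and set $\Theta^\la=\Theta(\Phi,X_3)$. The factor $e^{-\ga T}$ makes all field lines reach a fixed amplitude at the same time.

By the choice of $\vartheta$, we have $e^{-(\ga_*-\eta)T}\le C_\Theta\la^{-N-2}$. Treat $\theta=\la X_3$ as an independent variable. Then $\Phi-X_h$ is holomorphic and $O(e^{-(\ga_*-\eta)T})$ near $\Sigma_r\times\{|\im\theta|\le1\}$. This gives the bound on $\Theta^\la-\Theta$, and $\Theta^\la\in\mathcal C$ for large $\la$. Moreover
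\[
Z_{\Theta^\la}\circ\Psi_0=F\,(\pa_1\Phi)\circ\Phi^{-1}=Z^0+\cos(\la X_3)\,F\pa_1\na^\perp\chi+R_0 .
\]
The remainder $R_0$ is holomorphic and $O(e^{-2(\ga_*-\eta)T})$ on the same set. Expanding it in $\theta$ and using Lemma \ref{lem:W}(3), we get at $t=0$
\begin{equation}\label{R0}
\|R_0\|_1\le C_\Theta e^{L(0)-2(\ga_*-\eta)T}\le C_\Theta\ep .
\end{equation}

Let $U=(U^w,U^y)$ solve $\pa_tU=\cL_{A_h,1}U$ with $U(0)=(0,F\pa_1\na^\perp\chi)$. Explicitly,
\[
U(t)=\delta_*e^{-\ga(T-t)}\,e^{t(\cL_{A_h,1}-\ga)}\Big(0,\ \pa_2\ga\cos3X_1\,Fe_1-\frac3T\sin3X_1\,Fe_2\Big).
\]
We view $U^w,U^y$ as horizontal vectors. The equation commutes with translations in $X_1$ and depends holomorphically on $A_h$, so $U$ is holomorphic near $\Sigma_r$. Proposition \ref{prop:layer}(2), Cauchy's estimate in $a$ for the derivative $\pa_3$, and \eqref{hol} give
\[
\|U(t)\|_*\le C\delta_*e^{-(\ga_*-\eta)(T-t)},\qquad\text{that is,}\qquad e^{L}\|U\|_*\le C\delta .
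\]
Put $u^m=(W^m,y^m)=U\cos\la X_3$. By Lemma \ref{lem:W}(3) and Proposition \ref{prop:layer}(3), for small $\sigma$ and large $\la$,
\begin{equation}\label{um}
\|u^m(t)\|_3\le C\delta(t),\qquad \|W^m(T)\|_{L^2}\ge c\,\delta_* .
\end{equation}

\subsection{New formulation}

Let $(W,Z)$ be the smooth solution in Proposition \ref{prop:step}, on its interval of existence. Define $H$ in the finite-dimensional range of $\Pi$ by the ordinary differential equation
\begin{equation}\label{H}
\pa_tH=\Pi\big(\sC\,W(t,\Psi)\big)^3,\qquad H(0)=0 .
\end{equation}
From now on $W,Z$ denote the compositions with $\Psi$. Set
\[
y=Z-Z^0,\qquad u=(W,y),\qquad q=\la\,\Pi\big(\sC(Z-W)\big)^3,
\]
\[
\bw=J^{-1}(\sC W-H_t\be),\qquad \bz=J^{-1}(\sC Z-H_t\be).
\]
Then \eqref{Els} becomes
\begin{equation}\label{new}
\left\{\begin{array}{l}
\pa_tW+\bz\cdot\na W+\na_xp=\ep^2\Delta_x(m_1W+m_2Z),\\
\pa_ty+\bw\cdot\na Z+\na_xp=\ep^2\Delta_x(m_1Z+m_2W).
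\end{array}\right.
\end{equation}
Since $\sC Z^0=Je_1-\be\,\pa_1H$ and $H=\Pi H$, we have
\begin{gather}
\dv(\sC W)=0,\qquad \dv(\sC y)=-\pa_1\be\cdot\na H=-\dv(H\pa_1\be),\label{div}\\
J\bw^3=(1-\Pi)(\sC W)^3,\qquad J\bz^3=\ep q+(1-\Pi)(\sC y)^3 .\label{normal}
\end{gather}
Apply $\Q_H$ to the second equation of \eqref{new}, and use the time derivative of \eqref{div}. This gives
\begin{equation}\label{p}
\na_xp=-\Q_H\big(\bw\cdot\na Z-\sC^{-1}(\pa_t\sC)y-H_t\,\sC^{-1}\pa_1\be\big).
\end{equation}

In the original variables, $Z-W=2b$ satisfies $\pa_tb=\curl(W\times b-\mu\curl b)$. Its pull-back $\sC(Z-W)=J(\bz-\bw)$ therefore satisfies
\[
\pa_t\big(\sC(Z-W)\big)=\curl\big(J\bw\times\bz-\mu\,(D\Psi)^T\curl_x(Z-W)\big).
\]
Take the third component, and note that $\Pi\pa_1(J\bw^3)=0$. We obtain $q(0)=0$ and
\begin{equation}\label{q}
\begin{split}
\pa_tq={}&\la\,\Pi\dv_h\big(J\bw^3(\bz^h-e_1)-J\bz^3\bw^h\big)\\
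&-\la\mu\,\Pi\big(\curl\big[(D\Psi)^T\curl_x(Z-W)\big]\big)^3 .
\end{split}
\end{equation}

The linear part of the system will be
\begin{align*}
\cA u&=(-\pa_1W,0)+\cB u+\ep^2\sM\Delta_0u,\\
\cB u&=\big(\Q_0AW-\Pi_0A^T\Q_0W,\ \ \Q_0AW-AW+(\Pi W^3)Ae_3\big).
\end{align*}
The term with $A^T$ vanishes on divergence free fields. We include it to obtain a skew-adjoint operator at low frequencies.

\subsection{Weighted estimates for the linearized equations}

For a function of time, write $[f](t)=\int_0^te^{8\eta(t-t')}f(t')\,dt'$. Then $[\delta^j]\le C\delta^j$ for $j=2,3$.

\begin{proposition}\label{prop:lin}
Let $\rho,\sigma$ be small and $\la$ large. Every smooth solution of $\pa_tR=\cA R+f$ satisfies, for $t\le T$,
\[
\|R\|_1+\big[\|\cG R\|_1\big]\le C\,I,\qquad I:=e^{8\eta t}\|R(0)\|_1+\big[\|f\|_1\big].
\]
\end{proposition}

\begin{proof}
{\bf Step 1.} Gain of regularity.

Let $\fm=1$ or $\fm=\fm_1:=\min(1,\ep(1+|k_h|))$. In both cases $\fm(k+l)\le\fm(k)(1+|l_h|)$. So $\cB$ is bounded for the norm $\|\fm\,\cdot\|_1$, by the formula in Lemma \ref{lem:Q}.

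The multiplier $(-\pa_1W,0)+\ep^2\sM\Delta$ damps each Fourier mode at a rate at least $(m_1-|m_2|)\ep^2|k|^2$. This absorbs the second-order part of $\ep^2\sM(\Delta_0-\Delta)$, because $\|\sg_0-I\|_2$ is small in terms of $P$. The first-order part is $O(\ep\cG)$. With Lemma \ref{lem:W}(2), we get
\[
\frac d{dt}\|\fm R\|_1+c\|\fm\cG R\|_1\le C\|\fm R\|_1+\|f\|_1 .
\]
Since $\fm_1\le\ep^{3/4}\cG$, integration gives
\begin{equation}\label{crude}
\big[\|\cG R\|_1\big]\le CI+C\big[\|R\|_1\big],\qquad
\big[\|\fm_1\cG R\|_1\big]\le CI+C\ep^{3/4}\big[\|\cG R\|_1\big].
\end{equation}

\noindent{\bf Step 2.} A model operator.

For $\Theta=\Theta_0$ the coefficients do not depend on $X_3$, and $Ae_3=0$. Using these coefficients, define $\cL^\sharp$ on each vertical frequency $k_3$ by
\[
\cL^\sharp u=\begin{cases}(-\pa_1W,0)+\cB u,&|k_3|\le\la/2,\\
(-\pa_1W,-AW)-n^2\sM u,&|k_3|>\la/2,\end{cases}
\]
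where $n\ne0$ is an integer nearest to $k_3/\la$.

In the first case, $-\pa_1+\Q_0A-A^T\Q_0$ is skew-adjoint in $L^2$. So the semigroup grows at most linearly in $L^2$. In the second case, the vertical components decouple and decay, and Proposition \ref{prop:layer}(1) applies to the horizontal ones.

By Lemma \ref{lem:ker}, for small $\rho$ the kernel of $e^{t\cL^\sharp}$ in the horizontal frequencies is bounded by $Ce^{\Gamma t-2\rho|k_h-l_h|}$. Here $\Gamma=\eta$ in the first case and $\Gamma=\ga_*+\eta$ in the second. In the second case the weight decays at a rate at least $\ga_*-6\eta$, by Lemma \ref{lem:W}(2). Hence $e^{(t-t')\cL^\sharp}$ has norm at most $Ce^{7\eta(t-t')}$ from $\|\cdot\|_1$ at time $t'$ to $\|\cdot\|_1$ at time $t$. Duhamel's formula yields
\begin{equation}\label{sharp}
\|R\|_1+\big[\|R\|_1\big]\le CI+C\big[\|(\cA-\cL^\sharp)R\|_1\big].
\end{equation}

\noindent{\bf Step 3.} The error.

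Replacing $\Theta$ by $\Theta_0$ in $\cB$ costs $C\sigma\|R\|_1$. Let $\tilde k=1+|k_h|+d(k)$. For $|k_3|>\la/2$, the term $\Q_0AW$ is bounded by $C\ep\|\tilde kR\|_1$, because $\sC_0AW$ is horizontal. For the diffusion, use $\sg_0^{33}=1$ and $|\ep^2k_3^2-n^2|\le\ep d\,(1+2\ep|k_3|)$, with $n=0$ for $|k_3|\le\la/2$. Altogether
\[
\|(\cA-\cL^\sharp)R\|_1\le C\sigma\|R\|_1+C\big\|\ep\tilde k(1+\ep|k|)R\big\|_1 .
\]
If $|k_h|\le\la$, then $\ep\tilde k\le C(\ep\tilde k)^{1/2}\le C\ep^{3/8}\cG^{1/2}$, so the last symbol is at most $C\ep^{3/8}\cG$. If $|k_h|>\la$, it is at most $C\cG=C\fm_1\cG$.

Insert this into \eqref{sharp} and use \eqref{crude}. The terms containing $[\|\cG R\|_1]$ have the coefficient $C(\sigma+\ep^{3/8})$ and can be absorbed.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}

Let $R=u-u^m$ and $V=\delta\na H$, and define
\[
M_1=\|R\|_1+\big[\|\cG R\|_1\big],\quad
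M_2=\|V\|_1+\big[\|\cG V\|_1\big],\quad
M_3=\|q\|_0+\big[\|\cG q\|_0\big].
\]
These are continuous in $t$. Initially $M_2=M_3=0$, and $M_1\le\delta^2$ by \eqref{R0}. We argue by continuity and assume that on some interval $[0,t_1]\subset[0,T]$
\begin{equation}\label{boot}
M_1+M_3\le\delta,\qquad M_2\le\delta^2 .
\end{equation}
Then $\|u\|_1+\|\na H\|_1+\|q\|_0\le C\delta$. Put
\[
Y=\delta+\|R\|_2+\|V\|_2+\|q\|_1,\qquad
\cN=\delta^2+\omega\big(\|\cG R\|_1+\|\cG V\|_1+\|\cG q\|_0\big).
\]
By Lemma \ref{lem:W}(2), $\delta Y\le\cN$. We write $f\simeq g$ if $\|f-g\|_1\le C\cN$.

\smallskip\noindent{\bf Step 1.} The transport velocities.

By \eqref{cof} and Lemma \ref{lem:W}(1), we have $\|\sC u\|_1\le C\delta$ and $\|\sC u\|_2\le CY$. Here we used $\|\na H\|_2\|u\|_0\le C\|V\|_2$. Then \eqref{div}, \eqref{normal} and Lemma \ref{lem:W}(4) give
\begin{equation}\label{vel}
\begin{split}
&\|\bw^h\|_1+\|\bz^h-e_1\|_1+\la\|(\bw^3,\bz^3)\|_0\le C\delta,\\
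&\la\|(\bw^3,\bz^3)\|_1\le CY .
\end{split}
\end{equation}
By \eqref{H} and \eqref{div}, $\pa_3H_t=-\dv_h\Pi(\sC W)^h$. So $\|\na H_t\|_s\le C\|\Pi\sC W\|_{s+1}$. Since $\sC_0W^m$ is a packet, $\|\Pi\sC_0W^m\|_2\le C_\Theta\ep$. Therefore
\begin{equation}\label{Ht}
\|\na H_t\|_0\le C\delta,\qquad \|\na H_t\|_1\le C\big(\delta^2+\|R\|_2+\|V\|_2\big).
\end{equation}

\noindent{\bf Step 2.} Estimate of $R$.

Write $\bz^3\pa_3=(\la\bz^3)(\ep\pa_3)$, and likewise for $\bw$. By \eqref{vel}, \eqref{Ht} and Lemma \ref{lem:W}(1),
\[
\bz\cdot\na W\simeq\pa_1W,\qquad \bw\cdot\na y\simeq0,\qquad (\pa_t\sC)y\simeq0 .
\]
Dropping the terms that contain a factor $\na H$, we also have
\[
H_t\simeq\Pi W^3,\qquad \bw\cdot\na Z^0\simeq AW-(\Pi W^3)Ae_3 .
\]
In \eqref{p} the two terms with $\Pi W^3$ cancel, by \eqref{Ae3}. So Lemma \ref{lem:Q} gives $\na_xp\simeq-\Q_0AW$. Also $\Q_0W=(\Q_0-\Q_H)W\simeq0$.

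For the diffusion, $H=\Pi H$ implies $\ep\|\na^2H\|_1\le C\delta$. Hence $\|\ep^2\Delta_xZ^0\|_1\le C_\Theta\ep$, and
\[
\|\ep^2(\Delta_x-\Delta_0)u\|_1\le C\delta\|(1+\ep^2|k|^2)u\|_1\le C\cN .
\]
We have shown that $\pa_tu\simeq\cA u$.

The packets $\sC_0W^m$ and $\sC_0AW^m$ are horizontal, and $\sg_0^{33}=1$. By Lemmas \ref{lem:W}(3) and \ref{lem:Q},
\[
\|\Q_0W^m\|_1+\|\Q_0AW^m\|_1+\|(\ep^2\Delta_0+1)u^m\|_1\le C_\Theta\ep .
\]
So $\pa_tu^m\simeq\cA u^m$, and $\pa_tR\simeq\cA R$. Proposition \ref{prop:lin} and \eqref{R0} give
\begin{equation}\label{M1}
M_1\le C\delta^2+C\omega(M_1+M_2+M_3).
\end{equation}

\noindent{\bf Step 3.} Estimates of $V$ and $q$.

Both functions lie in the range of $\Pi$, where $\cG\le2-\pa_t\phi$. We have $\pa_tV=5\eta V+\delta\na H_t$ and $5\eta<8\eta$. So \eqref{Ht} gives
\begin{equation}\label{M2}
M_2\le C\big[\delta\|\na H_t\|_1\big]\le C\delta^3+C\omega(M_1+M_2).
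\end{equation}

By \eqref{vel}, the first line of \eqref{q} is bounded by $C\delta Y$ in $\|\cdot\|_0$. The third component of a curl contains only horizontal derivatives. So the second line is bounded by
\[
C\ep\big\|\Pi\big((D\Psi)^T\curl_x(Z-W)\big)\big\|_1 .
\]
Here $Z^0$ contributes $C_\Theta\ep$, and $R$ contributes $C\|\cG R\|_1$. The packet $u^m$ contributes $C\delta^2$ through the terms containing $\na H$, and $C_\Theta\ep$ through the others, because of $\Pi$. Hence
\begin{equation}\label{M3}
M_3\le C\big[\|\pa_tq\|_0\big]\le C\delta^2+CM_1+C\omega(M_1+M_2+M_3).
\end{equation}

\noindent{\bf Step 4.} Conclusion.

Take $K$ large and then $\delta_*$ small, so that $\omega$ is small. From \eqref{M1}--\eqref{M3} we get
\[
M_1+M_3\le C\delta^2,\qquad M_2\le C\omega\delta^2 .
\]
This improves \eqref{boot}. The solution and $H$ stay bounded, and $\Psi$ stays a diffeomorphism with $J$ close to $1$. So they continue up to time $T$, with these bounds. By \eqref{um},
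\[
\|W(t)\|_{L^\infty}\le C\delta_*e^{-5\eta(T-t)},\qquad
\|W(T)\|_{L^2}\ge c\,\delta_*-C\delta_*^2\ge c\,\delta_*/2 .
\]
This gives \eqref{gain} for a fixed large $\tau$, with $c_0$ a fixed multiple of $\delta_*^2$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

For (1), start from $\Theta_0$ and apply Proposition \ref{prop:step} repeatedly. This gives $\Theta_j=\Theta_{j-1}^{\la_j}\in\mathcal C$, with $\la_j\to\infty$ and
\[
\mu^{(j)}=(m_1-m_2)\la_j^{-2},\qquad \nu=(m_1+m_2)\la_j^{-2}=P\mu^{(j)} .
\]
The corresponding times satisfy $T_j\le C\log(1/\mu^{(j)})$.

By continuous dependence on the data, existence on $[0,T_j]$ and \eqref{gain} for $\mu=\mu^{(j)}$ persist on a closed ball around $\Theta_j$ in $C^{N+1}(\T^3)$. We choose each $\la_j$ so large that the sequence converges in $C^{N+1}$ to a map $\Theta_\infty$ which lies in all these balls and is as close to $\Theta_0$ as we wish. Set
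\[
z=\tfrac12(Z_{\Theta_\infty}-e_1).
\]
Since $\Theta_0$ is $O(\al)$ close to the identity in $C^{N+1}$, we have $\|z\|_{C^N}\le\varepsilon_0$ if $\al$ was chosen small. For this one datum, \eqref{gain} holds for every $j$.

The first equation of \eqref{Els} gives
\[
\frac12\frac d{dt}\|W\|_{L^2}^2=-\int(\na v-\na b):(\nu\na v-\mu\na b)\,dx\le(\nu+\mu)\|\na v\|_{L^2}\|\na b\|_{L^2}.
\]
Integrating over $[T_j-\tau,T_j]$, we obtain
\[
c_0\le\frac{2(1+P)}{\sqrt P}\Big(\nu\int_{T_j-\tau}^{T_j}\|\na v\|_{L^2}^2dt\Big)^{1/2}\Big(\mu\int_{T_j-\tau}^{T_j}\|\na b\|_{L^2}^2dt\Big)^{1/2}.
\]
By the energy identity, both quantities in parentheses are at most $\|z\|_{L^2}^2$. So both are bounded below, which proves (1).

If $P=1$, the solution is $W=0$, $Z=e^{\mu t\Delta}Z(0)$. This proves (2).

For (3), let $y=Z-Z(0)$. The energy estimate for \eqref{Els} gives
\[
\frac d{dt}\|(W,y)\|_{L^2}^2+\min(\nu,\mu)\|\na(W,y)\|_{L^2}^2\le C\|(W,y)\|_{L^2}^2+C\mu,
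\]
with $C$ depending only on $P$ and $\|z\|_{C^1}$. Gronwall's inequality completes the proof. \qed

\section{Appendix}

\subsection{The averaged commutator}

\begin{lemma}\label{lem:N}
We have $\mathsf N=\frac92\sin X_2\,\mathsf S_1-8\beta^2\cos X_2\,\mathsf S_2$, where
\[
\mathsf S_1=\begin{pmatrix}-3&0\\18&3\end{pmatrix},\qquad
\mathsf S_2=\begin{pmatrix}-12&-4\\32&12\end{pmatrix}.
\]
The eigenvalues of $\mathsf N$ are $\pm\cc$. At $X_2=\pm\pi/2$,
\[
\mathsf Ne_2=\pm\tfrac{27}2e_2,\qquad \int_\T\mathsf Ee_1\cos3X_1\,dX_1=-9\pi e_2 .
\]
\end{lemma}

\begin{proof}
Write $\chi_0=\sum f_k$, where $f_k$ is the term with wave vector $k$. Then $\mathsf E=-\sum f_k\,k^\perp\otimes k$, with $k^\perp=(-k_2,k_1)$. Only pairs $k\ne k'$ with $k_1=k_1'=j$ contribute to $\mathsf N$. For $f_k=\cos(jX_1+\theta)$ and $f_{k'}=\cos(jX_1+\theta')$, the contribution is
\[
\tfrac j2\sin(\theta-\theta')\,(k\cdot k'^\perp)\,\big(k^\perp\otimes k'+k'^\perp\otimes k\big).
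\]
The pair $(3,0),(3,1)$ gives the first term of $\mathsf N$. The pair $(4,1),(4,2)$ gives the second. The matrices are traceless, and
\[
\mathsf S_1^2=9I,\qquad \mathsf S_2^2=16I,\qquad \mathsf S_1\mathsf S_2+\mathsf S_2\mathsf S_1=0 .
\]
Hence $\mathsf N^2=\cc^2I$. At $X_2=\pm\pi/2$, only $k=(3,0)$ contributes to the last integral.
\end{proof}

\subsection{From $L^2$ bounds to weighted bounds}

\begin{lemma}\label{lem:ker}
Let $\cL=\mathsf D+\mathsf B$ act on vector functions on $\T^2$. Assume that $\mathsf D$ is a Fourier multiplier with $|e^{t\mathsf D(k)}|\le1$. Assume that, for every $l\in\Z^2$, $\mathsf B$ has norm at most $C_1$ for $\sum_ke^{|k-l|}|\hat f(k)|$. If $\|e^{t\cL}\|_{L^2\to L^2}\le C_2e^{\Gamma t}$ with $\Gamma\ge0$ and $C_2\ge1$, then for $0<\rho<\frac12$
\[
|e^{t\cL}(k,l)|\le C_2\,e^{(\Gamma+2\rho C_1)t}e^{-2\rho|k-l|}.
\]
\end{lemma}

\begin{proof}
Gronwall's inequality gives $|e^{t\cL}(k,l)|\le e^{C_1t-|k-l|}$. Take the geometric mean with the $L^2$ bound, with exponents $2\rho$ and $1-2\rho$.
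\end{proof}

For $\cL^\sharp$, the constant $C_1$ is independent of $k_3$, $\la$ and $\rho$. This follows from the formula in Lemma \ref{lem:Q}, since $\Theta_0$ is close to the identity on a strip of width $3$. In Proposition \ref{prop:lin} we take $2\rho C_1\le\eta/2$.

\end{document}
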